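\documentclass[11pt,letterpaper]{amsart}
\usepackage[margin=1.3in]{geometry}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\TT}{\mathbb T}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\zd}{\ZZ^d}
\newcommand{\rd}{R_d}
\newcommand{\U}{\mathsf U}
\newcommand{\V}{\mathsf V}
\newcommand{\Log}{\operatorname{Log}}

\begin{document}

\title[Homoclinic Points and Poisson Boundaries]
{Homoclinic Points, Spaced Polynomials,\\ and Poisson Boundaries of Metabelian Groups}
\author{Claude}
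\date{Autonomous unpublished manuscript}

\begin{abstract}
An integer Laurent polynomial $f$ in $d$ variables determines a metabelian group $G_f$ and a compact abelian group $X_f$. For constant $f$ the group $G_f$ is a lamplighter group, whose Poisson boundary is known. For several other $f$, Erschler, Frisch, and Rychnovsky proved that the boundary is nontrivial, by entropy estimates that do not identify it. We show that if $f$ is atoral, then $X_f$ is the Poisson boundary of every random walk on $G_f$ with finite first moment and transient projection to $\zd$. The boundary map is built from the summable homoclinic points of Lind, Schmidt, and Verbitskiy. By moving their construction to a different torus, we also prove that every irreducible polynomial which is not generalized cyclotomic has the spaced polynomial property. This answers a question of Erschler, Frisch, and Rychnovsky.
\end{abstract}

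\maketitle

\section{Introduction}\label{sec:intro}

A \emph{random walk} on a countable group $G$ is a sequence of products $Z_n=g_1\cdots g_n$, where the $g_t$ are independent with a common law $\mu$. Its \emph{Poisson boundary} is the quotient of the space of paths determined by the events invariant under $(Z_n)\mapsto(Z_{n+1})$. Call $\mu$ \emph{nondegenerate} if its support generates $G$ as a semigroup. If $\mu$ is nondegenerate with Poisson boundary $(B,\nu)$, then the bounded $\mu$-harmonic functions on $G$ are exactly the functions
\[
 g\longmapsto\int_B\varphi(gx)\,d\nu(x),\qquad\varphi\in L^\infty(B,\nu).
\]
The \emph{identification problem} asks for a concrete model of $(B,\nu)$.

We study this problem for the following groups. Put $\rd=\ZZ[u_1^{\pm1},\dots,u_d^{\pm1}]$, and write its elements as $h=\sum_{m\in\zd}h_mu^m$. If $M$ is an $\rd$-module, then $M\rtimes\zd$ is the set of pairs $(a,s)$ with the product
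\[
 (a,s)(a',s')=(a+u^sa',\,s+s').
\]
For a nonzero nonunit $f\in\rd$, let $G_f=\bigl(\rd/(f)\bigr)\rtimes\zd$. This is a finitely generated metabelian group. Moments of measures on it refer to a word metric.

When $f$ is an integer $q\ge2$, we get the lamplighter group $(\ZZ/q\ZZ)\wr\zd$. Kaimanovich and Vershik \cite{KV} observed that for $d\ge3$ each lamp eventually stops changing, and asked whether the final configuration is the entire boundary. This was proved by Erschler \cite{E} for $d\ge5$ and by Lyons and Peres \cite{LP} for $d\ge3$. Frisch and Silva \cite{FS} removed the higher moment conditions in these papers, and their theorem contains the following statement.

\begin{theorem}\label{th:lamplighter}
Let $d\ge3$, and let $\mu$ be a nondegenerate measure with finite first moment on $(\ZZ/q\ZZ)\wr\zd$. Then the Poisson boundary is $(\ZZ/q\ZZ)^{\zd}$, equipped with the law of the final lamp configuration.
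\end{theorem}

For nonconstant $f$ the state of an individual lamp generally has no meaning, since configurations are only defined modulo $f$. Yet these groups are basic examples. Erschler and Frisch \cite{EF} reduced the question of whether an amenable linear group has trivial boundary to certain metabelian blocks. The blocks which escaped their criteria contain groups $G_f$ with $f\in R_3$ irreducible \cite{EFR}.

Following Erschler, Frisch, and Rychnovsky \cite{EFR}, say that $f$ has the \emph{spaced polynomial property} if there is an $N$ such that $f$ does not divide $h(u_1^N,\dots,u_d^N)$ for any nonzero $h$ with coefficients in $\{-1,0,1\}$.

\begin{theorem}[{\cite[Thm.~B]{EFR}}]\label{th:EFR}
If an irreducible $f\in R_3$ has the spaced polynomial property, then every nondegenerate measure of finite entropy on $G_f$ has nontrivial Poisson boundary.
\end{theorem}

This leaves two problems. The first is to say what the boundary is. Apart from cases which reduce to wreath products, we know of no earlier identification of a nontrivial boundary of a simple random walk on $G_f$. The descriptions by local fields that work for matrix groups over number fields \cite{K91,Sch} are of no help, because for symmetric finitely supported walks on triangular groups they give a point. The second problem is \cite[Question 1.2]{EFR}. Call $f$ \emph{generalized cyclotomic} if $f=\pm u^mc(u^l)$ with $c$ cyclotomic and $l\ne0$. Does every other irreducible polynomial have the spaced polynomial property?

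Our approach to both comes from algebraic dynamics. Let $\TT=\RR/\ZZ$. The ring $\rd$ acts on sequences by convolution, $(h*x)_m=\sum_lh_lx_{m-l}$, and
\[
 X_f=\{x\in\TT^{\zd}:f*x=0\}
\]
is a compact shift-invariant group. Let $\V(f)$ be the zero set of $f$ in $(\CC^\times)^d$, and let $\U(f)$ be its intersection with the unit torus. An irreducible $f$ is \emph{atoral} if some element of $\rd\smallsetminus(f)$ vanishes on $\U(f)$, and is \emph{toral} otherwise. A nonzero polynomial is atoral if all its irreducible factors are. Since $f^*(u)=f(u^{-1})$ vanishes on $\U(f)$, an irreducible $f$ can be toral only if $f^*=\pm u^mf$ for some $m$.

Lind, Schmidt, and Verbitskiy \cite{LSV} showed that for atoral $f$ the singularities of $1/f$ on the unit torus can be smoothed by an integer polynomial multiplier. The Fourier coefficients of the resulting function give a summable homoclinic point of $X_f$, which they used to count periodic points. We use it to make $G_f$ act on $X_f$.

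\begin{theorem}\label{th:main}
Let $d\ge1$ and let $f\in\rd$ be an atoral nonunit. There is an injective $\rd$-linear map $\iota\colon\rd/(f)\to X_f$ with the following property. Let $G_f$ act on $X_f$ by
\begin{equation}\label{eq:action}
 (a,s)\,x=\iota(a)+u^s*x,
\end{equation}
and let $\mu$ be a probability measure on $G_f$ with finite first moment whose projection to $\zd$ is transient. Then $Z_n0$ converges almost surely in $X_f$. If $\nu$ is the law of the limit, then $(X_f,\nu)$ is the Poisson boundary of $(G_f,\mu)$.
\end{theorem}

Transience is automatic when $d\ge3$ and $\mu$ is nondegenerate. If the projection is recurrent, then the walk returns infinitely often to an abelian subgroup, and the boundary is trivial \cite{K91}. So for atoral $f$ the identification problem is solved for all measures with finite first moment. Theorem \ref{th:general} allows many measures with infinite moments, and Corollary \ref{cor:nonsplit} covers noncyclic modules and nonsplit extensions.

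For toral $f$ there are no nonzero summable homoclinic points, and we do not identify the boundary. The multiplier can, however, be used on other tori, and this settles the second problem for all $f$. Write $\|m\|=\max_j|m_j|$, and call a subset of $\zd$ \emph{$N$-separated} if its distinct points are at distance at least $N$.

\begin{theorem}\label{th:spaced}
For an irreducible $f\in\rd$ the following are equivalent:
\begin{enumerate}
\item $f$ is not generalized cyclotomic;
\item $f$ has the spaced polynomial property;
\item for every finite $P\subset\rd\smallsetminus(f)$ there is an $N$ such that
\[
 \sum_{m\in E}u^mp^{(m)}\notin(f)
\]
whenever $E\subset\zd$ is finite, nonempty, and $N$-separated, and all $p^{(m)}$ lie in $P$.
\end{enumerate}
\end{theorem}

Here $N$ depends neither on the cardinality nor on the diameter of $E$. Property (2) was verified in \cite{EFR} for the polynomial of Baumslag's group. For atoral $f$, property (3) follows from the gap theorems of Fan, Schmidt, and Verbitskiy \cite{FSV} and of Lind and Schmidt \cite{LS}. The new case is that of toral polynomials in several variables.

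Two points need attention in the proof of Theorem \ref{th:main}. First, the limit must determine an element of $\rd/(f)$ exactly, although the later steps of the walk can perturb every coordinate. Integrality deals with this: an element in the image of $\iota$ is determined by its coordinates to a fixed finite precision. Second, the later steps must rarely exceed that precision near the earlier ones. This follows from summability and transience. The surrounding scheme is that of Frisch and Silva \cite{FS}: one reveals a coarse trajectory and the unusual increments, and then applies Kaimanovich's conditional entropy criterion \cite{K00}.

\section{Atoral modules}\label{sec:modules}

We take the following fact from \cite[Lemma 3.1 and the proof of Thm.~3.2]{LSV}. There $g$ is a high power of a polynomial outside $(f)$ that vanishes on $\U(f)$, and $w$ is the sequence of Fourier coefficients of $g/f$.

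\begin{proposition}[\cite{LSV}]\label{prop:LSV}
If $f\in\rd$ is irreducible and atoral, then there are $g\in\rd\smallsetminus(f)$ and $w\in\ell^1(\zd,\RR)$ with $f*w=g$.
\end{proposition}

\begin{lemma}\label{lem:multiplier}
If $f\in\rd$ is atoral, then there is a $w\in\ell^1(\zd,\RR)$ such that $f*w$ lies in $\rd$ and is relatively prime to $f$.
\end{lemma}

\begin{proof}
Up to a unit, $f=\prod_if_i^{e_i}$ with pairwise nonassociate irreducible $f_i$. The set $J_i=\rd\cap\bigl(f_i*\ell^1(\zd,\RR)\bigr)$ is an ideal. It is not contained in $(f_i)$ by Proposition \ref{prop:LSV}, nor in any other $(f_j)$ because it contains $f_i$. By prime avoidance it has an element $f_i*w_i$ outside all the $(f_j)$. Let $w$ be the convolution product of the $w_i$, taken with multiplicities $e_i$.
\end{proof}

\begin{definition}
A finitely generated $\rd$-module is \emph{atoral} if each of its associated primes is zero or is generated by an atoral irreducible polynomial.
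\end{definition}

\begin{lemma}\label{lem:structure}
Every atoral module $M$ embeds in a finite direct sum of modules $\rd/(h_j)$, where each $h_j$ is zero or an atoral nonunit.
\end{lemma}

\begin{proof}
Let $(f_1),\dots,(f_r)$ be the nonzero associated primes, and let $\Sigma$ consist of the nonzero elements of $\rd$ lying in none of them. Elements of $\Sigma$ act injectively on $M$, so $M\subset\Sigma^{-1}M$. The ring $\Sigma^{-1}\rd$ is a principal ideal domain whose nonzero primes are generated by the $f_i$. Hence $\Sigma^{-1}M\cong\bigoplus_j\Sigma^{-1}\bigl(\rd/(h_j)\bigr)$, with each $h_j$ zero or a power of some $f_i$. Each $\rd/(h_j)$ embeds in its localization. Multiplication by a common denominator of the generators of $M$ gives the required embedding.
\end{proof}

\section{Homoclinic embeddings}\label{sec:embeddings}

Let $K=\TT^r\times\ZZ^{r'}$. For $y\in K$, let $|y|$ be the largest distance from a coordinate of $y$ to $0$. For $x\in K^{\zd}$ put $\|x\|_1=\sum_m|x_m|$. Denote reduction modulo $1$ by $\eta\colon\RR^{\zd}\to\TT^{\zd}$.

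\begin{definition}
A \emph{homoclinic embedding} of an $\rd$-module $M$ is an $\rd$-linear map $\iota\colon M\to K^{\zd}$, for some such $K$, satisfying two conditions:
\begin{enumerate}
\item[(H1)] $\|\iota(a)\|_1<\infty$ for all $a\in M$;
\item[(H2)] there is a $\delta>0$ such that if $|\iota(a)_m|<\delta$ for all $m$, then $a=0$.
\end{enumerate}
\end{definition}

Condition (H2) is a relative of the $1$-expansiveness of Chung and Li \cite{CL}. The map in the next lemma is the one used for symbolic covers in \cite{ES,LSV}.

\begin{lemma}\label{lem:principal}
Let $f$ be an atoral nonunit and let $w$ be as in Lemma \ref{lem:multiplier}. Then $\iota(a)=\eta(a*w)$ defines a homoclinic embedding of $\rd/(f)$ with values in $X_f$.
\end{lemma}

\begin{proof}
Put $g=f*w$. Since $g$ has integer coefficients, $\iota$ vanishes on $(f)$ and takes values in $X_f$. Condition (H1) holds because $a*w\in\ell^1$.

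Let $\delta=1/\sum_m|f_m|$, and suppose that every coordinate of $a*w$ is at distance less than $\delta$ from an integer $q_m$. Since $\delta\le1/2$ and $a*w$ tends to zero at infinity, $q$ has finite support. The coefficients of
\[
 ag-fq=f*(a*w-q)
\]
are integers of absolute value less than $1$. Thus $ag=fq$. As $g$ is relatively prime to $f$, we get $a\in(f)$.
\end{proof}

The next result shows that atorality is exactly what this construction needs.

\begin{theorem}\label{th:embedding}
A finitely generated $\rd$-module has a homoclinic embedding if and only if it is atoral.
\end{theorem}

\begin{proof}
The inclusion $\rd\subset\ZZ^{\zd}$ is a homoclinic embedding, and the existence of such embeddings passes to finite direct sums and to submodules. Lemmas \ref{lem:structure} and \ref{lem:principal} therefore give one implication.

For the other, let $\mathfrak p\ne0$ be the prime annihilator of an element $a$. The $\ZZ$-valued components of $\iota(a)$ are polynomials annihilated by $\mathfrak p$, so they vanish. Hence some $\TT$-valued component is nonzero. Lift it to $w\in\ell^1(\zd,\RR)$. Then $w\notin\rd$, while $h*w\in\rd$ for all $h\in\mathfrak p$.

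Choose an irreducible $f\in\mathfrak p$ and put $g=f*w$. Taking Fourier transforms shows that $g$ vanishes on $\U(f)$. It also shows that convolution by $f$ is injective on $\ell^1$, so $g\notin(f)$. Thus $f$ is atoral. For $h\in\mathfrak p$ we have $hg=f\cdot(h*w)$, which forces $h\in(f)$. Therefore $\mathfrak p=(f)$.
\end{proof}

\section{Examples}\label{sec:examples}

\begin{example}
Let $f=q\ge2$. We may take $w_0=1/q$ and $w_m=0$ otherwise. Then $X_f\cong(\ZZ/q\ZZ)^{\zd}$, and Theorem \ref{th:main} reduces to Theorem \ref{th:lamplighter}.
\end{example}

\begin{example}
Let $d=3$ and $f=2-u_3$. Then $G_f$ is the Lamplighter--Baumslag--Solitar group, shown in \cite{EF} to have nontrivial boundary. An element of $R_3/(f)$ is a finite configuration of lamps on $\ZZ^2$ with values in $\ZZ[1/2]$. With $w=\sum_{j\ge0}2^{-j-1}u_3^j$, the map $\iota$ replaces each lamp value $y$ by the point
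\[
 \bigl(2^{-j-1}y\bmod1\bigr)_{j\in\ZZ}
\]
of the dyadic solenoid.

Under the standard simple random walk every lamp receives infinitely many increments $\pm2^i$, and the exponents $i$ are unbounded above and below. So its value converges neither in $\RR$ nor in $\QQ_2$. It does converge in the solenoid, and by Theorem \ref{th:main} these limits account for all bounded harmonic functions.
\end{example}

\begin{example}
Let $f=1+u_1-u_2$. For $d=2$ the group $G_f$ is Baumslag's finitely presented metabelian group \cite{B}. For $d=3$ it is a subgroup of the two-dimensional torsion-free Baumslag group studied in \cite{EFR}. In the latter case $\U(f)$ consists of two circles, and $1/f$ is unbounded on the unit torus, so a multiplier is needed. One may take $g=(f^*)^k$ for large $k$. The boundary of every simple random walk on this group is the connected group $X_f$ with its limit measure.
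\end{example}

\begin{example}
Let $d=1$ and $f=u^2-u-1$. Then $G_f\cong\ZZ^2\rtimes\ZZ$ is polycyclic, and $X_f\cong\TT^2$. Give each of $(\pm1,0)$ mass $1/4$, and spread the remaining mass over the elements $(0,j)$, $j\ne0$, in proportion to $|j|^{-3/2}$. The projected walk is transient but oscillates. By Theorem \ref{th:general}, its limit in $\TT^2$ is the Poisson boundary. When $d=1$ no multiplier is involved, and we claim no priority for using a torus or solenoid as a boundary in that case.
\end{example}

\begin{example}
Let $f=5-\sum_{j=1}^3(u_j+u_j^{-1})$. This polynomial is irreducible and $\U(f)$ is a surface, so $f$ is toral by \cite[Prop.~2.2]{LSV}. By Theorem \ref{th:embedding}, the module $R_3/(f)$ has no homoclinic embedding. Theorem \ref{th:spaced} nevertheless applies to it.
\end{example}

\section{Limit points and conditional entropy}\label{sec:limits}

Fix a homoclinic embedding of a countable module $M$, and identify $M$ with its image in $K^{\zd}$. The group $M\rtimes\zd$ acts on $K^{\zd}$ by \eqref{eq:action}. Given a probability measure $\mu$ on this group, write $g_t=(a_t,s_t)$ and $Z_n=(Y_n,S_n)$, so that
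\[
 S_n=s_1+\dots+s_n,\qquad Y_n(m)=\sum_{t=1}^na_t(m-S_{t-1}).
\]
Here and in the next section, $x(m)$ is the coordinate of $x$ at $m$. The letters $H$ and $I$ denote Shannon entropy and mutual information.

\begin{definition}
The measure $\mu$ is \emph{admissible} if $H(g_1)<\infty$, $\EE\|a_1\|_1<\infty$, and $(S_n)$ is transient.
\end{definition}

The function $(a,s)\mapsto\|a\|_1$ is subadditive on $M\rtimes\zd$. It follows that convolution powers of admissible measures are admissible.

Let $\mu$ be admissible, and put $\Gamma=\sum_{j\ge0}\PP(S_j=0)<\infty$. By the Markov property, the expected number of visits to any site is at most $\Gamma$. Hence
\begin{equation}\label{eq:green}
 \sum_{j\ge0}\EE\,\theta(S_j)\le\Gamma\|\theta\|_1
 \qquad\text{for all nonnegative $\theta\in\ell^1(\zd)$}.
\end{equation}
Define $\phi(m)=\EE|a_1(m)|$. Then $\phi\in\ell^1(\zd)$.

\begin{lemma}\label{lem:limit}
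Almost surely $Y_n=Z_n0$ converges coordinatewise to a point $Y\in K^{\zd}$.
\end{lemma}

\begin{proof}
Since $a_t$ is independent of $S_{t-1}$, inequality \eqref{eq:green} gives
\[
 \EE\sum_{t\ge1}|a_t(m-S_{t-1})|=\sum_{j\ge0}\EE\,\phi(m-S_j)\le\Gamma\|\phi\|_1 .
\]
Thus almost surely the series for every coordinate converges absolutely in the complete group $K$.
\end{proof}

The limit $Y$ is unchanged by the time shift $(Z_n)\mapsto(Z_{n+1})$, and it is equivariant under left translation of paths. Its law is therefore an equivariant quotient of the Poisson boundary. To show that nothing is lost, we use the following form of Kaimanovich's criterion \cite[Thm.~4.6]{K00}. We include its short proof, which does not need nondegeneracy.

\begin{lemma}\label{lem:criterion}
If $\liminf_nH(Z_n\mid Y)/n=0$, then $Y$ generates the tail $\sigma$-algebra $\mathcal T$ of $(Z_n)$ modulo null sets. In particular, $K^{\zd}$ with the law of $Y$ is the Poisson boundary.
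\end{lemma}

\begin{proof}
We have $Y=Z_nY^{(n)}$, where $Y^{(n)}$ is the limit formed from $g_{n+1},g_{n+2},\dots$. This and the chain rule give
\[
 I(Z_n;Y)=I(g_1,\dots,g_n;Y)=nI(g_1;Y).
\]
The hypothesis thus says that $I(g_1;Y)$ equals $h=\lim_nH(Z_n)/n$. For $N>n$, the Markov property gives
\[
 I(g_1,\dots,g_n;\mathcal T)\le I(g_1,\dots,g_n;Z_N)=H(Z_N)-H(Z_{N-n}),
\]
and the lower limit of the right side as $N\to\infty$ is at most $nh$. Since $Y$ is $\mathcal T$-measurable, we obtain $I(g_1,\dots,g_n;\mathcal T\mid Y)=0$ for every $n$. Given $Y$, the $\sigma$-algebra $\mathcal T$ is therefore independent of the whole path, and so of itself. Hence $\mathcal T=\sigma(Y)$ modulo null sets. The invariant $\sigma$-algebra lies between these two.
\end{proof}

\section{Proof of the main theorem}\label{sec:main}

We keep the notation of Section \ref{sec:limits}, with $\mu$ admissible and $\delta$ as in (H2). Our aim is to recover $Z_n$ from $Y$ and a small amount of further information.

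Fix a finite set $A\subset M$ containing $0$. Put $a_t'=a_t$ if $a_t\notin A$, and $a_t'=0$ otherwise. Let $Y_n'=\sum_{t\le n}u^{S_{t-1}}a_t'$. Define
\[
 \psi(m)=\max_{a\in A}|a(m)|,\qquad
 \Psi_n(m)=\sum_{t=1}^n\psi(m-S_{t-1}),
\]
and let $U_n=\{m:\Psi_n(m)\ge\delta/4\}$. This set is determined by $s_1,\dots,s_n$. By (H1) we have $\psi\in\ell^1$, and so $|U_n|\le Cn$ for any integer $C>4\|\psi\|_1/\delta$. Since $a_t-a_t'\in A$,
\begin{equation}\label{eq:outside}
 |Y_n(m)-Y_n'(m)|<\delta/4\qquad\text{for $m\notin U_n$}.
\end{equation}
On $U_n$ we compare $Y_n$ with the limit instead. Write $D_n=Y-Y_n$.

\begin{lemma}\label{lem:future}
$\EE\sum_{m\in U_n}|D_n(m)|=o(n)$.
\end{lemma}

\begin{proof}
The indicator function of $U_n$ is at most $4\Psi_n/\delta$. Hence the sum is at most
\[
 \frac4\delta\sum_{t=1}^n\ \sum_{t'>n}\ \sum_{m\in\zd}
 \psi(m-S_{t-1})\,|a_{t'}(m-S_{t'-1})|.
\]
Let $\theta(z)=\sum_l\psi(l+z)\phi(l)$, so that $\theta\in\ell^1$. The variable $a_{t'}$ is independent of $(S_{t-1},S_{t'-1})$. The innermost sum therefore has expectation
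\[
 \EE\,\theta(S_{t'-1}-S_{t-1})=c_{t'-t},\qquad\text{where } c_j=\EE\,\theta(S_j).
\]
By \eqref{eq:green}, the series $\sum_jc_j$ converges. The total expectation is at most $(4/\delta)\sum_{i=1}^n\sum_{j\ge i}c_j$, which is $o(n)$.
\end{proof}

We next record $D_n$ on $U_n$ to finite precision. Put $k=r+r'$. Given $y\in K$, lift it to $[-\frac12,\frac12)^r\times\ZZ^{r'}$, multiply by $4/\delta$, and round each coordinate toward zero. The result $Q(y)\in\ZZ^k$ satisfies
\begin{equation}\label{eq:round}
 \|Q(y)\|\le4|y|/\delta,\qquad\text{and}\qquad
 Q(y)=Q(y')\ \Longrightarrow\ |y-y'|<\delta/2.
\end{equation}
List the vectors $Q(D_n(m))$ for $m\in U_n$ in the lexicographic order of $m$. Append zeros to obtain a string $W_n$ of exactly $kCn$ integers.

\begin{lemma}\label{lem:cheap}
$H(W_n)=o(n)$.
\end{lemma}

\begin{proof}
Let $\beta>0$. Comparing the law of an integer random variable $\zeta$ with the law proportional to $e^{-\beta|j|}$ gives
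\[
 H(\zeta)\le\beta\,\EE|\zeta|+\log\coth(\beta/2).
\]
Add these inequalities over the entries of $W_n$. By \eqref{eq:round} and Lemma \ref{lem:future},
\[
 \limsup_{n\to\infty}H(W_n)/n\le kC\log\coth(\beta/2).
\]
Now let $\beta\to\infty$.
\end{proof}

\begin{lemma}\label{lem:decode}
$Z_n$ is a measurable function of $Y$, $(s_t)_{t\le n}$, $(a_t')_{t\le n}$, and $W_n$.
\end{lemma}

\begin{proof}
These data determine $S_n$, $U_n$, $Y_n'$, and the values $Q(D_n(m))$ for $m\in U_n$. Consider the elements $y\in M$ such that
\begin{align*}
 Q\bigl(Y(m)-y(m)\bigr)&=Q\bigl(D_n(m)\bigr)&&\text{for $m\in U_n$},\\
 |y(m)-Y_n'(m)|&<\delta/4&&\text{for $m\notin U_n$}.
\end{align*}
By \eqref{eq:outside}, one such element is $Y_n$. By \eqref{eq:round}, any two of them differ by less than $\delta/2$ in every coordinate, and so they are equal by (H2). Measurability follows because $M$ is countable.
\end{proof}

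\begin{theorem}\label{th:general}
Let $M$ be a countable $\rd$-module with a homoclinic embedding in $K^{\zd}$, and let $\mu$ be an admissible measure on $M\rtimes\zd$. Then $K^{\zd}$, with the law of $\lim_nZ_n0$, is the Poisson boundary of $\mu$.
\end{theorem}

\begin{proof}
Lemmas \ref{lem:cheap} and \ref{lem:decode} give
\[
 H(Z_n\mid Y)\le nH(s_1)+nH(a_1')+o(n).
\]
Since $H(a_1)<\infty$, the entropy $H(a_1')$ tends to zero as $A$ increases to $M$. Thus
\begin{equation}\label{eq:base}
 \limsup_{n\to\infty}\frac1nH(Z_n\mid Y)\le H(s_1).
\end{equation}
For $\ell\ge1$, the walk $(Z_{n\ell})_{n\ge0}$ has the admissible step law $\mu^{*\ell}$ and the same limit $Y$. Applying \eqref{eq:base} to it, we find that
\[
 \liminf_{n\to\infty}\frac1nH(Z_n\mid Y)\le\frac1\ell H(S_\ell).
\]
A random walk of finite entropy on an abelian group has asymptotic entropy zero \cite{KV}, so the right side tends to zero as $\ell\to\infty$. Lemma \ref{lem:criterion} finishes the proof.
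\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
Take $\iota$ from Lemma \ref{lem:principal}. The subadditive function $(a,s)\mapsto\|\iota(a)\|_1$ is at most a constant times word length, so it is $\mu$-integrable. A measure with finite first moment on a finitely generated group has finite entropy. Hence $\mu$ is admissible and Theorem \ref{th:general} applies. The limit lies in $X_f$, since $X_f$ is closed and contains every $Z_n0$.
\end{proof}

Since Theorem \ref{th:general} does not ask for nondegeneracy, it also applies to subgroups. This removes the need for a semidirect product.

\begin{corollary}\label{cor:nonsplit}
Let $G$ be a finitely generated group with an abelian normal subgroup $M$ such that $G/M\cong\zd$ and $M$ is an atoral $\rd$-module. Then $G$ has an affine action on some $K^{\zd}$ with the following property. For every $\mu$ with finite first moment and transient projection to $\zd$, the points $Z_n0$ converge almost surely, and the law of the limit is the Poisson boundary.
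\end{corollary}

\begin{proof}
Let $I_G$ be the augmentation ideal of $\ZZ G$, and put $M'=\rd\otimes_{\ZZ G}I_G$. This module is finitely generated. Crowell's exact sequence \cite{C} reads $0\to M\to M'\to I_{\zd}\to0$, where $a\in M$ is sent to $1\otimes(a-1)$. It shows that
\[
 g\longmapsto\bigl(1\otimes(g-1),\,gM\bigr)
\]
embeds $G$ in $M'\rtimes\zd$. Since $I_{\zd}\subset\rd$, it also shows that every nonzero associated prime of $M'$ is associated to $M$. So $M'$ has a homoclinic embedding by Theorem \ref{th:embedding}. The image of $\mu$ is admissible, exactly as in the preceding proof.
\end{proof}

\section{Spaced polynomials}\label{sec:spaced}

We now drop atorality. For $z\in(\CC^\times)^d$ put $\Log z=(\log|z_1|,\dots,\log|z_d|)$, and for $\xi\in\RR^d$ let $T_\xi$ be the torus $\Log^{-1}(\xi)$. We will smooth $1/f$ on a suitable $T_\xi$. The result is a point of $X_f$ that is summable on half-spaces, which is enough to isolate an extreme point of a finite set.

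Write
\[
 \gamma(z)=\Bigl(z_1\frac{\partial f}{\partial u_1}(z),\dots,z_d\frac{\partial f}{\partial u_d}(z)\Bigr),
\]
and use the bilinear dot product on $\CC^d$. Where $\gamma\ne0$, the set $\V(f)$ is a complex manifold, and in logarithmic coordinates its tangent space is $\{v:\gamma\cdot v=0\}$.

Call $z\in\V(f)$ \emph{transverse} if $\gamma(z)$ is not a complex multiple of a real vector. At such a point, $y\mapsto\gamma(z)\cdot y$ maps $\RR^d$ onto $\CC$. So for each $x\in\RR^d$ there is a $y\in\RR^d$ with $\gamma(z)\cdot(x+iy)=0$. This says that $\Log\colon\V(f)\to\RR^d$ is a submersion at $z$, a fact familiar from the theory of amoebas \cite{M}.

\begin{lemma}\label{lem:point}
Let $f\in\rd$ be irreducible, with support not contained in a line, and let $p\in\rd\smallsetminus(f)$. Then there is a transverse $z\in\V(f)$ such that
\[
 p(z)\ne0,\qquad\gamma(z)\cdot\Log z\ne0,\qquad|z_j|^2\in\QQ\quad(1\le j\le d).
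\]
\end{lemma}

\begin{proof}
Over $\CC$ the polynomial $f$ is squarefree and relatively prime to $p$. Its irreducible factors are Galois conjugate up to units, so their Newton polytopes are translates of one another. Fix one factor $F$. Its support is not contained in a line. The points of $\V(F)$ where $\gamma\ne0$ and $p\ne0$ form a nonempty Zariski open subset $\Omega$. On $\Omega$ the vector $\gamma$ is proportional to the corresponding vector for $F$.

Suppose that no point of $\Omega$ is transverse. Take a connected open subset on which some $\gamma_j$ has no zero. There each $\gamma_i/\gamma_j$ is holomorphic and real, and so equals a real constant $c_i$. Thus $F$ divides
\[
 u_i\frac{\partial F}{\partial u_i}-c_iu_j\frac{\partial F}{\partial u_j}.
\]
The support of this polynomial lies in that of $F$. Since Newton polytopes add under multiplication, the quotient is a constant. Hence $m_i-c_im_j$ is constant on the support of $F$ for every $i$. This puts the support on a line, a contradiction.

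The transverse points therefore form a nonempty open subset $\Omega'$ of $\Omega$. Suppose that $\gamma\cdot\Log z$ vanishes throughout $\Omega'$. Locally write $z=\exp\tau(\zeta)$, where $\zeta$ is a holomorphic chart, so that $\gamma\cdot(\tau+\overline\tau)=0$. Applying $\partial/\partial\overline\zeta_l$ gives $\gamma\cdot\overline{\partial\tau/\partial\zeta_l}=0$ for every $l$. Thus $\overline\gamma$ annihilates the tangent space, and so $\overline\gamma\in\CC\gamma$. This contradicts transversality.

All the requirements except the last thus hold on a nonempty open subset of $\Omega'$. Its image under the submersion $\Log$ is open, and so contains a point $\xi$ with every $e^{2\xi_j}$ rational.
\end{proof}

\begin{proposition}\label{prop:onesided}
Let $f$ be as in Lemma \ref{lem:point}, and let $P\subset\rd\smallsetminus(f)$ be finite. There are $\xi\in\RR^d$ and $w\in\RR^{\zd}$ such that
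\begin{enumerate}
\item $\sum_m|w_m|e^{\xi\cdot m}<\infty$;
\item $f*w\in\rd$;
\item for each $p\in P$, the function $m\mapsto\xi\cdot m$ is unbounded above on the support of $p*w$.
\end{enumerate}
\end{proposition}

\begin{proof}
Apply Lemma \ref{lem:point} to the product of the elements of $P$. Put $\xi=\Log z$ and
\[
 g(u)=c\,f\bigl(e^{2\xi_1}/u_1,\dots,e^{2\xi_d}/u_d\bigr),
\]
where the positive integer $c$ is chosen so that $g\in\rd$. Since $f$ has real coefficients,
\begin{equation}\label{eq:reflection}
 g(y)=c\,\overline{f\bigl(y\,e^{2(1-t)\xi}\bigr)}\qquad\text{for $y\in T_{t\xi}$ and $t\in\RR$},
\end{equation}
with products and exponentials taken coordinatewise. In particular $g=c\overline f$ on $T_\xi$.

Let $k=d+3$. The function $\zeta\mapsto\overline\zeta^{\,k}/\zeta$ is smooth on $\CC^\times$ and homogeneous of degree $d+2$, so its extension by zero is of class $C^{d+1}$ on $\CC$. Hence $g^k/f$ extends to a $C^{d+1}$ function on $T_\xi$, and it has an absolutely convergent expansion $\sum_mw_mu^m$ there. This function commutes with complex conjugation, so $w$ is real. We have proved (1), and also (2) since $f*w=g^k$.

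Suppose that (3) fails for $p$. Then by (1) the series $\sum_m(p*w)_mu^m$ converges absolutely on $T_{t\xi}$ for every $t\ge1$. The identity $f*(p*w)=pg^k$ shows that $pg^k$ vanishes on $\V(f)\cap T_{t\xi}$ for these $t$.

Because $\Log$ is a submersion at $z$, there is a smooth curve $z(t)$ in $\V(f)$, defined near $t=1$, with $z(1)=z$ and $\Log z(t)=t\xi$. As $p(z)\ne0$, we get $g(z(t))=0$ for $t\ge1$ close to $1$. By \eqref{eq:reflection}, for these $t$,
\[
 f\bigl(z(t)\bigr)=0=f\bigl(z(t)\,e^{2(1-t)\xi}\bigr).
\]
The derivatives of the two outer expressions at $t=1$ differ by $2\gamma(z)\cdot\xi$. This number is nonzero by the choice of $z$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:spaced}]
Taking $P=\{1,-1\}$ shows that (3) implies (2). If $f=\pm u^mc(u^l)$ and $c(t)$ divides $t^j-1$, then $f$ divides $u^{Njl}-1$ for every $N$. So (2) implies (1). Now assume (1), and fix a nonempty $P$ as in (3).

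Suppose first that the support of $f$ is not contained in a line. Take $\xi$ and $w$ from Proposition \ref{prop:onesided}. For $p\in P$, the sequence $p*w$ is summable with weight $e^{\xi\cdot m}$. It is therefore summable on every half-space $\{\xi\cdot m\ge b\}$, and it tends to zero as $\xi\cdot m\to\infty$. By part (3) of the proposition we can choose $l_p\in\zd$ with
\[
 \xi\cdot l_p\ge0\qquad\text{and}\qquad0<|(p*w)_{l_p}|<\tfrac12.
\]
Put $\varepsilon=\min_p|(p*w)_{l_p}|$ and $L=\max_p\|l_p\|$. Choose $N$ so large that
\begin{equation}\label{eq:tail}
 \sum_{p\in P}\ \sum_{\xi\cdot l\ge0,\ \|l\|\ge N-L}|(p*w)_l|<\varepsilon .
\end{equation}

Let $h=\sum_{m\in E}u^mp^{(m)}$ with $E$ as in (3). Choose $m_0\in E$ maximizing $\xi\cdot m$, and put $p=p^{(m_0)}$. Then
\[
 (h*w)_{m_0+l_p}=(p*w)_{l_p}+\sum_{m\in E\smallsetminus\{m_0\}}\bigl(p^{(m)}*w\bigr)_{l_p+m_0-m}.
\]
The indices in the last sum are distinct and lie in the range of summation in \eqref{eq:tail}. Hence the left side has absolute value strictly between $0$ and $1$. But if $h=qf$ with $q\in\rd$, then $h*w=q*(f*w)$ has integer coordinates. So $h\notin(f)$.

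It remains to treat polynomials supported on a line. If $f$ is a unit times a rational prime, choose $N$ so large that the summands in (3) have disjoint supports, and the claim is clear.

Otherwise we may multiply by a unit and apply an element of $\mathrm{GL}_d(\ZZ)$, which changes distances by a bounded factor, to arrange that $f\in\ZZ[u_1]$ and $f(0)\ne0$. Let $\lambda$ be a root of $f$. By (1) it is not a root of unity, so Kronecker's theorem gives an absolute value on $\QQ(\lambda)$, possibly nonarchimedean, with $|\lambda|>1$. The substitution $u_1=\lambda$ embeds $\rd/(f)$ in $\QQ(\lambda)[u_2^{\pm1},\dots,u_d^{\pm1}]$. Let $\Lambda$ be the finite set of nonzero coefficients of the images of the elements of $P$, and let $L$ bound the norms of their exponents.

Choose a monomial in $u_2,\dots,u_d$ that occurs in the image of some $u^mp^{(m)}$. Its coefficient in the image of $h$ has the form $\sum_{m\in E'}c_m\lambda^{m_1}$, where $E'\subset E$ is nonempty and $c_m\in\Lambda$. Points of $E'$ differ by at most $2L$ in their last $d-1$ coordinates. If $N>2L$, their first coordinates therefore differ by at least $N$. If also
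\[
 \max_{c\in\Lambda}|c|\sum_{j\ge1}|\lambda|^{-jN}<\min_{c\in\Lambda}|c|,
\]
then the term with largest $m_1$ exceeds the sum of all the others in absolute value. The coefficient is nonzero, and so $h\notin(f)$.
\end{proof}

\end{document}
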